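\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}

\begin{document}

\title[Waring--Goldbach with a missing digit]{The Waring--Goldbach problem for primes with a missing digit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Waring--Goldbach problem in primes whose decimal expansion omits a prescribed digit. There is an absolute constant $C$ such that, whenever $k\geq 2$ and $s\geq C^k$, every large integer satisfying the necessary congruence condition is a sum of $s$ $k$th powers of such primes. The number of summands has to grow exponentially with $k$. The same conclusion holds in any base for any set of digits whose differences are coprime, provided that the primes with these digits have the expected order of magnitude.
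\end{abstract}

\maketitle

\section{Introduction}

The Waring--Goldbach problem asks for representations
\begin{equation}\label{eq:WG}
N=p_1^k+\dots+p_s^k
\end{equation}
with $p_1,\dots,p_s$ prime. By work of Vinogradov and Hua (see \cite{Hua}), these exist for all large $N$ in the appropriate residue class as soon as $s$ is large in terms of $k$. One can take $s=(4+o(1))k\log k$; see Kumchev and Wooley \cite{KW} for refinements.

Fix a digit $a_0\in\{0,\dots,9\}$, and let $\CP_{a_0}$ be the set of primes whose decimal expansion does not contain $a_0$. Maynard \cite[Theorem 1.1]{Maynard} proved that this set is infinite, and more precisely that
\begin{equation}\label{eq:Maynard}
|\CP_{a_0}\cap[1,x)|\asymp \frac{x^{\log 9/\log 10}}{\log x}\qquad (x\geq 4).
\end{equation}
Thus $\CP_{a_0}$ is thinner than the set of all primes by a power of $x$. The purpose of this paper is to solve \eqref{eq:WG} with every $p_i$ in $\CP_{a_0}$.

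For an infinite set of primes $\CP$ with least element $p_0$, put
\[
\Delta_k(\CP)=\gcd\{p^k-p_0^k: p\in\CP\}.
\]
We call $N$ \emph{admissible} (for $\CP$, $k$ and $s$) if $N\equiv sp_0^k \pmod{\Delta_k(\CP)}$. Clearly only admissible integers can be written in the form \eqref{eq:WG} with $p_i\in\CP$.

\begin{theorem}\label{th:decimal}
There is an absolute constant $C$ with the following property. Let $a_0\in\{0,\dots,9\}$, $k\geq 2$ and $s\geq C^k$. Then every sufficiently large admissible integer is a sum of $s$ $k$th powers of primes, none of which contains the decimal digit $a_0$.
\end{theorem}

For example $\Delta_2(\CP_7)$ divides both $3^2-2^2$ and $5^2-2^2$, so all large integers are sums of a fixed number of squares of primes having no digit $7$.

In contrast with the classical problem, the bound $C^k$ is optimal up to the value of $C$. Indeed, let $u=a_0$ if $a_0\neq 0$ and $u=10$ if $a_0=0$. No element of $\CP_{a_0}$ lies in $[u10^n,(u+1)10^n)$. Hence, if $s<(11/10)^k$, there is no representation when
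\[
s(u10^n)^k<N<((u+1)10^n)^k,
\]
and for large $n$ this interval contains admissible integers.

The only information on $\CP_{a_0}$ that we import is the lower bound in \eqref{eq:Maynard}, and Theorem~\ref{th:decimal} is a special case of the following result.

\begin{theorem}\label{th:general}
Let $g\geq 2$, and let $\CD\subseteq\{0,\dots,g-1\}$ be a set of at least two digits whose differences have greatest common divisor $1$. Put $\kappa=\log|\CD|/\log g$. Let $\CP$ be any set of primes whose base $g$ digits all lie in $\CD$, and assume that
\begin{equation}\label{eq:lower}
|\CP\cap[1,x]|\gg \frac{x^{\kappa}}{\log x}
\end{equation}
for all large $x$. Then there is a constant $C=C(g,\CD,\CP)$ such that, for $k\geq 2$ and $s\geq C^k$, every sufficiently large admissible integer is a sum of $s$ $k$th powers of elements of $\CP$.
\end{theorem}

Earlier work on additive problems with restricted digits deals either with powers or with primes. Green \cite{Green} showed that, for any base $g\geq 3$ and any two coprime digits, every large integer is a sum of at most $g^{160k^2}$ $k$th powers of \emph{integers} written with those digits. Mean values of Weyl sums over certain sets with restricted digits had been studied by Biggs \cite{Biggs}. For primes, Leng and Sawhney \cite{LS} proved the three primes theorem with one digit missing in a \emph{sufficiently large} base. As far as we know, no finite value of $s$ was previously available in Theorem~\ref{th:decimal} for any $k\geq2$. Our argument uses $k\geq 2$ in an essential way, and says nothing about the linear case.

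\section{Outline of proof}

A direct application of the circle method would require the distribution of $\CP$ in arithmetic progressions and short intervals. The hypothesis \eqref{eq:lower} gives no such information, and at any one scale $\CP$ may well be concentrated in a residue class or a short interval. We therefore divide the summands into two groups.

The first group consists of primes of the largest possible order of magnitude. Using only an upper bound sieve, we show that the sums of their $k$th powers fill a translate of a Bohr set, about which we know nothing beyond its rank and radius. The second group consists of primes of all smaller sizes, and we show that the sums of their $k$th powers meet \emph{every} translate of such a Bohr set. The principle that a non-translation-invariant equation can be solved by finding the variables in all translates of Bohr sets appears in work of Matom\"aki and Shao \cite{MS} on almost twin primes. They verify it by sieving inside the Bohr set, whereas we use a descent through the scales.

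\subsection{Notation}

We write $e(x)=e^{2\pi i x}$, $\|x\|$ for the distance from $x$ to $\Z$, and $\E$ for an average or an expectation. Implied constants may depend on $g$, $\CD$ and $\CP$, but never on $k$. The meaning of ``sufficiently large'' may depend on $k$. We put
\[
\CK_n=\Big\{\sum_{0\leq i<n}d_ig^i: d_i\in\CD\Big\}.
\]
The digits of a uniformly random element of $\CK_n$ are independent.

\subsection{A criterion for additive bases}

The strategy just described leads to the following general statement, which is proved in Section~\ref{sec:criterion}.

\begin{theorem}\label{th:criterion}
Let $h\geq1$ be an integer and let $K,\Lambda\geq 2$. Let $A=\{a_1<a_2<\cdots\}$ be an infinite set of integers with
\begin{equation}\label{eq:ratio}
a_1=1,\qquad a_{i+1}\leq\Lambda a_i\quad(i\geq 1).
\end{equation}
Suppose that for every large integer $M$ there is a probability measure $\nu$ on $A\cap[1,M]$ with
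\begin{equation}\label{eq:moment}
\int_0^1\Big|\sum_a\nu(a)e(\theta a)\Big|^{2h}\,d\theta\leq \frac KM.
\end{equation}
Then every large integer is a sum of $O(hL^3+\Lambda L^2)$ elements of $A$, where $L=\log(2hK)$ and the implied constant is absolute.
\end{theorem}

Schnirelmann's method would give a bound polynomial in $K$. In our application $K$ is doubly exponential in $k$, so the logarithmic dependence is what produces the bound $C^k$.

\subsection{A mean value estimate for primes with restricted digits}

The hypothesis \eqref{eq:moment} will be supplied by the next result. It is essential that no power of $\log X$ is lost here.

\begin{theorem}\label{th:mean}
Let $k\geq 2$. There is a positive integer $h\ll k^22^k$ such that the following holds for all sufficiently large $n$. Let $X=g^n$ and let $\CB$ be any set of primes in $\CK_n\cap[X/g,X)$. Then $|\CB|\ll|\CD|^n/n$ and
\[
\int_0^1\Big|\sum_{p\in\CB}e(\theta p^k)\Big|^{2h}\,d\theta\leq \exp\big(O(k^44^k)\big)\Big(\frac{|\CD|^n}{n}\Big)^{2h}X^{-k}.
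\]
\end{theorem}

In Section~\ref{sec:deduction} we deduce the main theorems from Theorems~\ref{th:criterion} and~\ref{th:mean}. Section~\ref{sec:digits} collects what we need about the Fourier transform of $\CK_n$. In Section~\ref{sec:Weyl} we prove a Weyl inequality over $\CK_n$ which is uniform in the lower order coefficients. In Section~\ref{sec:mean} we insert sieve weights into it and obtain Theorem~\ref{th:mean}.

\section{The criterion for additive bases}\label{sec:criterion}

This section contains the proof of Theorem~\ref{th:criterion}. For a finite set $\Omega\subset\R/\Z$ and $y\in\Z$, write
\[
\|y\|_\Omega=\max_{\omega\in\Omega}\|\omega y\|,
\]
interpreted as $0$ if $\Omega$ is empty. The Bohr sets with frequency set $\Omega$ are the balls about $0$ for $\|\cdot\|_\Omega$. We begin by showing that short sums of elements of $A$ meet all their translates.

\begin{lemma}\label{le:descent}
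Let $A$ satisfy \eqref{eq:ratio}, let $d\geq 1$ be an integer and let $|\Omega|\leq d$. Every integer $x\geq 0$ can be written as $x=y+z$, where $z$ is a (possibly empty) sum of at most $3\Lambda(2d^2+1)$ elements of $A$, and
\[
0\leq y\leq x,\qquad \|y\|_\Omega\leq(2d^2+1)4^{-d}.
\]
\end{lemma}

\begin{proof}
Put $\rho=4^{-d}$. Call a set of integers separated if $\|u-u'\|_\Omega>\rho$ for all distinct elements $u,u'$. For an integer $m\geq 0$, let $J(m)$ be the largest size of a separated subset of $[0,m]$. Dividing $(\R/\Z)^\Omega$ into cubes of side $\rho$, we see that
\begin{equation}\label{eq:packing}
1\leq J(m)\leq 4^{d^2}.
\end{equation}
We describe a round of reduction, to be applied to any $x\geq1$. Let $m\geq 0$ be the least integer with $2J(m)>J(2x)$.

We claim that there is an integer $x'$ with
\begin{equation}\label{eq:jump}
0\leq x'\leq\min(x,2m),\qquad \|x-x'\|_\Omega\leq\rho.
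\end{equation}
If $2m>x$, take $x'=x$. Otherwise, let $U\subseteq[0,m]$ be a separated set of size $J(m)$. The sets $U+m$ and $U+x$ are separated subsets of $[0,2x]$, and their sizes add up to more than $J(2x)$. Hence $\|(u+x)-(u'+m)\|_\Omega\leq\rho$ for some $u,u'\in U$, and $x'=m+u'-u$ satisfies \eqref{eq:jump}.

Starting from $x'$, we now repeatedly subtract the largest element of $A$ not exceeding the current value, stopping if we reach $0$. By \eqref{eq:ratio}, each subtraction multiplies the value by at most $1-1/\Lambda$. After at most $3\Lambda$ subtractions we therefore reach an integer $x''$ with $0\leq x''\leq x'/8$. This ends the round.

If $x''\geq1$, then $2x''\leq m/2<m$, and so $J(2x'')\leq J(2x)/2$ by the minimality of $m$. In this case we start a new round with $x''$ in place of $x$. By \eqref{eq:packing}, we arrive at $0$ after at most $2d^2+1$ rounds. The lemma follows on letting $y$ be the sum of the differences $x-x'$, and $z$ the sum of the differences $x'-x''$, over all rounds.
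\end{proof}

It remains to find a translate of a Bohr set of small rank in a sumset of $A$. We use Bogolyubov's method, controlling the rank through a maximal dissociated set as in Chang's work \cite{Chang}. Since we only need Fourier coefficients of modulus close to $1$, the triangle inequality is enough to bound the size of this set (compare \cite{GR}).

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
Let $d$ be the least integer with $d\geq14$ and $2^d\geq300hKd^3$, so that $d\ll L$. Put
\[
\gamma=\frac1{4hd^2},\qquad t=2h+8hd^3\leq10hd^3.
\]
Let $N$ be large, let $M=\lfloor N/t\rfloor$, and let $\nu$ be as in \eqref{eq:moment}. Write $\widehat\nu(\xi)=\sum_a\nu(a)e(\xi a)$, and let $\Xi$ be the subgroup of $\R/\Z$ of order $2N$. Since $hM<2N$, orthogonality gives
\begin{equation}\label{eq:discrete}
\sum_{\xi\in\Xi}|\widehat\nu(\xi)|^{2h}=2N\int_0^1|\widehat\nu(\theta)|^{2h}\,d\theta\leq3tK\leq\frac{2^d}{10}.
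\end{equation}

Let $\Gamma=\{\xi\in\Xi:|\widehat\nu(\xi)|^2\geq1-\gamma\}$, and let $\Omega\subseteq\Gamma$ be a maximal subset whose subset sums are all distinct. By maximality, every element of $\Gamma$ is a linear combination of the elements of $\Omega$ with coefficients in $\{-1,0,1\}$. The function
\[
\big(1-|\widehat\nu(\xi)|^2\big)^{1/2}=\Big(\frac12\sum_{a,a'}\nu(a)\nu(a')\,|1-e(\xi(a-a'))|^2\Big)^{1/2}
\]
is subadditive in $\xi$ by Minkowski's inequality. Thus any sum $\xi$ of at most $d$ elements of $\Gamma$ satisfies
\[
|\widehat\nu(\xi)|^{2h}\geq(1-d^2\gamma)^h\geq\frac34 .
\]
By \eqref{eq:discrete} there are fewer than $2^d$ such sums, and hence $|\Omega|<d$.

Let $r$ be the $t$-fold convolution of $\nu$. This is a probability measure on $[1,N]$, so $r(x_0)\geq1/N$ for some $x_0\in[1,N]$. Apply Lemma~\ref{le:descent} to write $N-x_0=y+z$. Then $x_0+y\in[1,N]$, and since $d\geq14$ we have
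\[
\|\xi y\|\leq d(2d^2+1)4^{-d}\leq2^{-d-1}\qquad(\xi\in\Gamma).
\]
For $\xi\in\Xi\setminus\Gamma$ we have instead $|\widehat\nu(\xi)|^{t-2h}\leq(1-\gamma)^{4hd^3}\leq e^{-d}$. Fourier inversion modulo $2N$ and \eqref{eq:discrete} now give
\[
2N|r(x_0+y)-r(x_0)|\leq\sum_{\xi\in\Xi}|\widehat\nu(\xi)|^t\,|e(\xi y)-1|\leq\big(\pi2^{-d}+2e^{-d}\big)\frac{2^d}{10}<1.
\]
Therefore $r(x_0+y)>0$, and $x_0+y$ is a sum of $t$ elements of $A$. It follows that $N=(x_0+y)+z$ is a sum of at most $t+3\Lambda(2d^2+1)\ll hL^3+\Lambda L^2$ elements of $A$.
\end{proof}

\section{Proof of Theorems~\ref{th:decimal} and~\ref{th:general} assuming Theorem~\ref{th:mean}}\label{sec:deduction}

\begin{proof}[Proof of Theorem~\ref{th:general}]
Summing the first assertion of Theorem~\ref{th:mean} (with $k=2$, say) over $n$, and recalling \eqref{eq:lower}, we find that
\[
|\CP\cap[1,x]|\asymp \frac{x^\kappa}{\log x}
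\]
for large $x$. This has two consequences. First, the ratio of consecutive elements of $\CP$ is bounded. Second, for every large $x$ there is an $n$ with
\begin{equation}\label{eq:goodscale}
x\ll g^n\leq x,\qquad|\CP\cap[g^{n-1},g^n)|\gg\frac{|\CD|^n}{n}.
\end{equation}

Let $p_0<p_1$ be the two least elements of $\CP$, and set
\[
A=\{1\}\cup\{p^k-p_0^k:p\in\CP,\ p>p_0\}.
\]
Since $p^k-p_0^k\asymp p^k$ for $p\geq p_1$, the condition \eqref{eq:ratio} holds with $\Lambda=\exp(O(k))$. Given a large $M$, choose $n$ as in \eqref{eq:goodscale} with $x=M^{1/k}$, and let $\nu$ be the uniform measure on the numbers $p^k-p_0^k$ with $p\in\CP\cap[g^{n-1},g^n)$. As $g^{-nk}\leq\exp(O(k))/M$, Theorem~\ref{th:mean} shows that \eqref{eq:moment} holds with
\[
h\ll k^22^k,\qquad\log K\ll k^44^k.
\]
By Theorem~\ref{th:criterion}, there is an integer $s_0\leq\exp(O(k))$ such that every large integer is a sum of at most $s_0$ elements of $A$.

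We now remove the artificial element $1$. Call a number $p^k-p_0^k$ with $p\in\CP$ a shifted power; in particular $0$ and $W=p_1^k-p_0^k$ are shifted powers. For every $a\in A$, the integer $Wa$ is a sum of at most $W$ shifted powers. Hence every large multiple of $W$ is a sum of at most $Ws_0$ shifted powers.

The shifted powers generate the subgroup $\Delta_k(\CP)\Z/W\Z$ of $\Z/W\Z$. Each class in this subgroup therefore contains a sum of at most $W$ shifted powers, and we fix one such sum for each class. It follows that every large multiple of $\Delta_k(\CP)$ is a sum of at most $W(s_0+1)$ shifted powers.

Choose $C$ so that $W(s_0+1)\leq C^k$ for all $k\geq2$. If $s\geq C^k$ and $N$ is large and admissible, then, after padding with zeros, $N-sp_0^k$ is a sum of exactly $s$ shifted powers. This is the required representation of $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:decimal}]
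Take $g=10$, $\CD=\{0,\dots,9\}\setminus\{a_0\}$ and $\CP=\CP_{a_0}$. The set $\CD$ contains two consecutive digits, and \eqref{eq:lower} holds by \eqref{eq:Maynard}. Thus Theorem~\ref{th:general} applies, and we take the largest of the ten resulting constants.
\end{proof}

\section{The Fourier transform of a set with restricted digits}\label{sec:digits}

For $\ell\geq1$ and $\alpha\in\R/\Z$, let
\[
F_\ell(\alpha)=\big|\E_{y\in\CK_\ell}e(\alpha y)\big|=\prod_{0\leq i<\ell}F_1(g^i\alpha).
\]
Let $\CF(Z)$ denote the set of elements of $\Q/\Z$ whose denominator is at most $Z$ and coprime to $g$. Averages of $F_\ell$ of the kind below are a standard tool for sets with restricted digits; see \cite{DM,Konyagin,Maynard}. We need the exponent $\varepsilon$ to be small in terms of $k$, and so we give the proof.

\begin{lemma}\label{le:digits}
For $0<\varepsilon\leq1$ there is a positive integer $T=T(\varepsilon)\ll1/\varepsilon$ with the following properties.
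\begin{enumerate}
\item For every $\ell\geq1$,
\[
\int_0^1F_\ell(\alpha)^T\,d\alpha\leq g^{(\varepsilon-1)\ell}.
\]
\item If $Z\geq2$ and $m\geq T\lceil2\log_gZ\rceil$, then
\[
\sum_{\zeta\in\CF(Z)}F_m(\zeta)\leq g^2Z^{2\varepsilon}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since the differences of $\CD$ have greatest common divisor $1$, we have $F_1(\alpha)<1$ for $\alpha\notin\Z$. Hence there is a constant $\lambda<1$ such that $F_1(\alpha)\leq\lambda$ whenever $\|\alpha\|\geq g^{-2}$. Choose $T\ll1/\varepsilon$ so that $1+g\lambda^T\leq g^\varepsilon$.

Let $\alpha\in[0,1)$ have base $g$ digits $t_1,t_2,\dots$. If $t_i\neq t_{i+1}$, then $\|g^{i-1}\alpha\|\geq g^{-2}$. Thus
\[
F_\ell(\alpha)\leq\lambda^{\#\{1\leq i\leq\ell:\ t_i\neq t_{i+1}\}}.
\]
Let $I$ run over the intervals of length $g^{-\ell-1}$ obtained by prescribing $t_1,\dots,t_{\ell+1}$. Summing over these digits one at a time gives
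\begin{equation}\label{eq:intervals}
\sum_I\sup_{\alpha\in I}F_\ell(\alpha)^T\leq g(1+g\lambda^T)^\ell\leq g^{1+\varepsilon\ell},
\end{equation}
which implies (1).

For (2), take $\ell=\lceil2\log_gZ\rceil$. The points of $\CF(Z)$ are $Z^{-2}$-separated, so each interval $I$ contains at most one of them. Moreover $F_m(\zeta)\leq\prod_{0\leq i<T}F_\ell(g^{i\ell}\zeta)$, and multiplication by $g$ permutes $\CF(Z)$. By H\"older's inequality and \eqref{eq:intervals},
\[
\sum_{\zeta\in\CF(Z)}F_m(\zeta)\leq\sum_{\zeta\in\CF(Z)}F_\ell(\zeta)^T\leq g^{1+\varepsilon\ell}\leq g^2Z^{2\varepsilon}.\qedhere
\]
\end{proof}

\section{Exponential sum estimates}\label{sec:Weyl}

From now on $k\geq2$ and $X=g^n$. We measure how far $\theta\in\R$ is from rationals with small denominator by
\[
H(\theta)=\min_{q\geq1}\max\big(q,\ X^k\|q\theta\|\big).
\]
Note that $1\leq H(\theta)\leq X^k$.

\begin{proposition}\label{prop:Weyl}
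There is a constant $c=c(g,\CD)\in(0,1)$ such that, with
\begin{equation}\label{eq:sigma}
\sigma=\frac{c}{k^22^k},
\end{equation}
we have
\[
\big|\E_{x\in\CK_n}e(\theta x^k+Q(x))\big|\ll H(\theta)^{-\sigma}
\]
for all $\theta\in\R$ and all real polynomials $Q$ of degree less than $k$.
\end{proposition}

Green \cite{Green} proved a logarithm-free estimate of this type for $k$th powers, with an exponent of size $g^{-O(k^2)}$. As in his proof, we begin by splitting the digits into $k$ groups and applying the Cauchy--Schwarz inequality to each. We use short blocks of consecutive digits, which we then slide along the expansion; this is the source of the larger exponent.

\begin{proof}
Write $S$ for the average to be estimated, and let $r=T(1/100)$ be as in Lemma~\ref{le:digits}. We shall show that, for a sufficiently large constant $C_0$ and every integer $j\geq C_0k$,
\begin{equation}\label{eq:inverse}
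|S|^{2^k}\geq2^{-j/2}\quad\Longrightarrow\quad H(\theta)\leq g^{100r^2k^2j}.
\end{equation}
This suffices. Indeed, we may assume that $H(\theta)>1$. Let $j\geq0$ be the largest integer with $g^{100r^2k^2j}<H(\theta)$. Then $|S|\ll2^{-j/2^{k+1}}$, by \eqref{eq:inverse} if $j\geq C_0k$ and trivially otherwise. Since $j+1\geq\log_gH(\theta)/(100r^2k^2)$, the proposition follows.

Suppose then that $j\geq C_0k$ and $|S|^{2^k}\geq2^{-j/2}$. Put
\[
\ell=20r^2kj,\qquad Y=g^\ell.
\]
We must prove that $H(\theta)\leq Y^{5k}$. This is trivial if $n<3\ell$, so we assume that $n\geq3\ell$.

\smallskip
\emph{Step 1: Differencing.}
Choose $k$ disjoint blocks of consecutive positions in $\{0,\dots,n-1\}$, the first two of length $\ell$ and the other $k-2$ of length $j$. Their total length $t$ is at most $3\ell$. Let $m_i$ be the lowest position in the $i$th block, and put $m=m_1+\dots+m_k$. A random element of $\CK_n$ has the form
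\[
x=x_0+g^{m_1}y_1+\dots+g^{m_k}y_k,
\]
where $x_0,y_1,\dots,y_k$ are independent, $y_1,y_2$ are uniform on $\CK_\ell$, and $y_3,\dots,y_k$ are uniform on $\CK_j$.

Fix $x_0$ and apply the Cauchy--Schwarz inequality once for each $y_i$. The $k$-fold difference of our polynomial with steps $h_1,\dots,h_k$ is $k!\,\theta h_1\cdots h_k$, so the resulting bound depends neither on $x_0$ nor on $Q$. We obtain
\[
|S|^{2^k}\leq\E\, e(k!\,\theta g^mz_1\cdots z_k),
\]
where $z_i=y_i-y_i'$ and the $y_i'$ are independent copies of the $y_i$. The probability that $z_3\cdots z_k=0$ is at most $k2^{-j}\leq2^{-j/2-1}$. Hence there is a value $w$ of $z_3\cdots z_k$ (with $w=1$ when $k=2$) such that $1\leq|w|\leq g^{kj}\leq Y^{1/10}$ and
\begin{equation}\label{eq:bilinear}
\E\, e(\alpha z_1z_2)\geq2^{-j},\qquad\text{where }\alpha=k!\,\theta g^mw.
\end{equation}

\smallskip
\emph{Step 2: A rational approximation for each $m$.}
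For $i=1,2$, let $Z_i$ be a sum of $r$ independent copies of $z_i$, with $Z_1$ and $Z_2$ independent. Since $\E\, e(\beta z_i)=F_\ell(\beta)^2\geq0$ for all $\beta$, two applications of Jensen's inequality give
\[
\E\, e(\alpha Z_1Z_2)\geq\big(\E\, e(\alpha z_1Z_2)\big)^r\geq\big(\E\, e(\alpha z_1z_2)\big)^{r^2}\geq2^{-r^2j},
\]
by \eqref{eq:bilinear}. We have $|Z_i|\leq rY$, and by Parseval's identity and Lemma~\ref{le:digits}(1),
\[
\sum_u\Pr(Z_i=u)^2=\int_0^1F_\ell(\beta)^{4r}\,d\beta\leq Y^{-0.99}.
\]

By Dirichlet's theorem there are coprime $a,q$ with $1\leq q\leq Y^{1.8}$ and $|q\alpha-a|\leq Y^{-1.8}$. Suppose that $q>Y^{0.2}$. Split the range of $Z_1$ into $O(Y/q+1)$ intervals of length at most $q/2$. As $u$ runs over one of them, the points $\alpha u$ are $1/(2q)$-separated modulo $1$. The Cauchy--Schwarz inequality and the large sieve inequality \cite[Theorem 7.7]{IK} therefore give
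\[
|\E\, e(\alpha Z_1Z_2)|^2\ll Y^{-1.98}\Big(\frac Yq+1\Big)(Y+q)\ll Y^{-0.18}\leq2^{-7r^2j}.
\]
This is a contradiction if $C_0$ is large enough, and so $q\leq Y^{0.2}$. Taking $q_m=q|w|$, we conclude that
\begin{equation}\label{eq:approx}
k!\,\theta g^m=\frac{a_m}{q_m}+\varepsilon_m,\qquad a_m\in\Z,\quad1\leq q_m\leq Y^{0.3},\quad|\varepsilon_m|\leq Y^{-1.8}.
\end{equation}

\smallskip
\emph{Step 3: Sliding the blocks.}
When the blocks occupy the lowest $t$ positions, $m$ takes some value $m_-\leq kt$. We can move them to the highest $t$ positions, one block and one place at a time, keeping them disjoint. Hence \eqref{eq:approx} holds for every integer $m$ from $m_-$ to $m_+=m_-+k(n-t)$. For $m_-\leq m<m_+$ we have
\[
\Big|\frac{ga_m}{q_m}-\frac{a_{m+1}}{q_{m+1}}\Big|=|\varepsilon_{m+1}-g\varepsilon_m|\leq(g+1)Y^{-1.8}<\frac1{q_mq_{m+1}}.
\]
The left hand side must then vanish, so that $\varepsilon_{m+1}=g\varepsilon_m$. It follows that
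\[
|\varepsilon_{m_-}|\leq g^{-k(n-t)}\leq Y^{3k}X^{-k}.
\]
The integer $q^*=k!\,g^{m_-}q_{m_-}$ thus satisfies $q^*\leq Y^{5k}$ and $X^k\|q^*\theta\|\leq Y^{3k+1}$. Hence $H(\theta)\leq Y^{5k}$, as required.
\end{proof}

\section{Proof of Theorem~\ref{th:mean}}\label{sec:mean}

Let $\sigma$ be as in \eqref{eq:sigma}, and put
\[
R=X^{c_1\sigma^2},
\]
where $c_1=c_1(g,\CD)>0$ is a sufficiently small constant. We assume throughout that $n$ is large in terms of $k$.

\subsection{The sieve majorant}

We use Selberg's sieve in its Fourier-expanded form, the enveloping sieve of Ramar\'e \cite{Ramare} (see also Green and Tao \cite{GT}). In this section $r,r_1,r_2$ denote squarefree positive integers coprime to $g$. Let $c_r(x)=\sum_{(j,r)=1}e(jx/r)$ be the Ramanujan sum, where $j$ runs modulo $r$, and define
\[
\beta(x)=\frac1G\Big(\sum_{r\leq R}\frac{\mu(r)}{\varphi(r)}c_r(x)\Big)^2,\qquad G=\sum_{r\leq R}\frac1{\varphi(r)}\gg\log R.
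\]
Then $\beta\geq0$, and $\beta(p)=G$ for every prime $p>R$. Furthermore
\begin{equation}\label{eq:expansion}
\beta(x)=\sum_{r\leq R^2}b_rc_r(x),\qquad|b_r|\leq\frac{3^{\omega(r)}}{\varphi(r)}\ll r^{-9/10},
\end{equation}
where $\omega(r)$ is the number of prime factors of $r$.

To see this, expand the square as a sum over $r_1,r_2$, and use multiplicativity together with the identity $c_p^2=(p-1)+(p-2)c_p$. A pair contributing to $b_r$ has $[r_1,r_2]=ru$ with $u\mid(r_1,r_2)$. Each prime $p\mid r$ divides $r_1$, $r_2$ or both, and in each of the three cases contributes a factor at most $1/(p-1)$ in absolute value. The primes dividing $u$ contribute $1/\varphi(u)$, and the sum of this over $u$ is at most $G$.

\subsection{Weyl sums with sieve weights}

Put
\[
V(\theta)=\E_{x\in\CK_n}\beta(x)e(\theta x^k).
\]

\begin{proposition}\label{prop:sieved}
For all $\theta\in\R$ we have
\[
|V(\theta)|\leq\exp(O(1/\sigma))\,H(\theta)^{-\sigma/100}.
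\]
\end{proposition}

\begin{proof}
Write $H=H(\theta)$ and $S(\xi)=\E_{x\in\CK_n}e(\theta x^k+\xi x)$. By \eqref{eq:expansion},
\begin{equation}\label{eq:Vbound}
|V(\theta)|\ll\sum_{r\leq R^2}r^{-9/10}\sum_{(j,r)=1}|S(j/r)|.
\end{equation}
Let $U_0=H^{\sigma/4}$. Since $k\geq2$, Proposition~\ref{prop:Weyl} applies to each $S(j/r)$, and the terms with $r\leq U_0$ contribute $O(U_0^2H^{-\sigma})=O(H^{-\sigma/2})$. We may therefore assume that $U_0<R^2$, so that
\begin{equation}\label{eq:Hsmall}
H\leq X^{8c_1\sigma}.
\end{equation}

For the remaining terms we obtain cancellation from the middle digits of $x$. Write $\theta=a/q+\delta$ with $1\leq q\leq H$ and $|\delta|\leq HX^{-k}$. Factor $q=q_0q_1$, where $(q_1,g)=1$ and every prime factor of $q_0$ divides $g$. Let $m=\lfloor n/3\rfloor$. If $c_1$ is small enough, then $q_0\leq2^m$ by \eqref{eq:Hsmall}, and so $q_0\mid g^m$.

Write $x=x_0+g^my$, where $y\in\CK_m$ consists of the digits of $x$ in positions $m,\dots,2m-1$. Then
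\[
|\delta(x^k-x_0^k)|\leq kHX^{-1/3}.
\]
For fixed $x_0$, the function $y\mapsto e(a(x_0+g^my)^k/q)$ has period $q_1$. Since $g^m$ is invertible modulo $q_1$, we may write it as
\[
\sum_{b\bmod q_1}\lambda_{x_0}(b)\,e(bg^my/q_1),\qquad\text{where}\quad\sum_{b\bmod q_1}|\lambda_{x_0}(b)|^2=1.
\]
Averaging over $y$ first, we get
\begin{equation}\label{eq:middle}
|S(\xi)|\leq\E_{x_0}\sum_{b\bmod q_1}|\lambda_{x_0}(b)|\,F_m\big(g^m(\xi+b/q_1)\big)+O(kHX^{-1/3}).
\end{equation}
The error term contributes $O(kR^4HX^{-1/3})=O(1/H)$ to \eqref{eq:Vbound}.

Consider now a range $U<r\leq2U$ with $U_0\leq U\leq R^2$. We group the pairs $(j/r,b)$ according to the value of
\[
\zeta=\frac jr+\frac b{q_1}\in\CF(2UH).
\]
Write $j/r=j_1/r_1+j_2/r_2$ in $\Q/\Z$, with $r_1=(r,q_1)$ and $r_2=r/r_1$. As $r$ is squarefree, $r_2$ is coprime to $q_1$, and so $j_2/r_2$ is determined by $\zeta$. The number of pairs giving any one $\zeta$ is therefore at most
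\[
\sum_{\substack{r_1\mid q_1\\ r_1\leq2U}}r_1\leq(2U)^{3/2}\prod_{p\mid q_1}\big(1+p^{-1/2}\big)\ll U^{3/2}\exp\big(O(\sqrt{\log H})\big).
\]
Here we used that $\sum_{p\mid q_1}p^{-1/2}\leq2\omega(q_1)^{1/2}$. Different pairs giving the same $\zeta$ have different values of $b$. By the Cauchy--Schwarz inequality, the sum of $|\lambda_{x_0}(b)|$ over these pairs is thus $\ll U^{3/4}\exp(O(\sqrt{\log H}))$.

We sum over $\zeta$ using Lemma~\ref{le:digits}(2) with $\varepsilon=\sigma/400$ and $Z=2UH$, recalling that multiplication by $g^m$ permutes $\CF(Z)$. The hypothesis of the lemma holds if $c_1$ is small enough, because $T(\varepsilon)\ll1/\sigma$ and, by \eqref{eq:Hsmall}, $\log Z\ll c_1\sigma n$. Consequently the main term of \eqref{eq:middle} contributes to \eqref{eq:Vbound}, in the range $U<r\leq 2U$, an amount
\[
\ll U^{-9/10}\,U^{3/4}\exp\big(O(\sqrt{\log H})\big)(UH)^{\sigma/200}\leq\exp(O(1/\sigma))\,U^{-1/10}H^{\sigma/100}.
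\]
In the last step we used the inequality $B\sqrt{\log H}\leq(\sigma/200)\log H+50B^2/\sigma$. Summing over $U=2^iU_0$ gives $\exp(O(1/\sigma))H^{-\sigma/40+\sigma/100}$, which is acceptable.
\end{proof}

\subsection{Completion of the proof}

Every $p\in\CB$ exceeds $R$, so that $1_{\CB}\leq\beta/G$ on $\CK_n$, where $G\gg\sigma^2n$. Taking $k=2$ and $\theta=0$ in Proposition~\ref{prop:sieved}, we obtain
\[
|\CB|\leq\frac{|\CD|^nV(0)}{G}\ll\frac{|\CD|^n}{n},
\]
which is the first assertion of Theorem~\ref{th:mean}.

For the second, let $k\geq2$ be arbitrary and put $h=\lceil150/\sigma\rceil\ll k^22^k$. The integral in the theorem counts the solutions in $\CB$ of
\[
x_1^k+\dots+x_h^k=x_{h+1}^k+\dots+x_{2h}^k .
\]
This count can only increase when we let the $x_i$ run over $\CK_n$ with weights $\beta(x_i)/G$. By Proposition~\ref{prop:sieved}, the integral is therefore at most
\[
\Big(\frac{|\CD|^n}{G}\Big)^{2h}\int_0^1|V(\theta)|^{2h}\,d\theta\leq\exp(O(\sigma^{-2}))\Big(\frac{|\CD|^n}{n}\Big)^{2h}\int_0^1H(\theta)^{-3}\,d\theta.
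\]
For $B\geq1$, the set of $\theta\in[0,1]$ with $H(\theta)\leq B$ has measure at most $2B^2X^{-k}$. A dyadic decomposition shows that the last integral is $O(X^{-k})$. Since $\sigma^{-2}\ll k^44^k$, Theorem~\ref{th:mean} follows. \qed

\end{document}
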